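\documentclass{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}{\mathring{\omega}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Gromov-Witten invariants of $\bp^1$ and Eynard-Orantin invariants of smoothed nodal curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Norbury and Scott related the stationary Gromov-Witten invariants of $\bp^1$ to the Eynard-Orantin invariants of the curve $x=z+1/z$, $y=\ln z$. We prove such a relation, in all genera, for the smoothing of any nodal spectral curve on which $dy$ has simple poles at the nodes. As applications we obtain closed formulae for spectral curves of arbitrary genus, and show that the curve $P(x)=w+q/w$, $y=\ln w$ computes tautological integrals over moduli spaces of framed sheaves of rank $\deg P$.
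\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A spectral curve is a Riemann surface with two functions $x,y$ and a bidifferential $B$. From these data Eynard and Orantin \cite{EO} produce multidifferentials $\omega^g_n$ and numbers $F^g$ by a recursion at the zeros of $dx$, recalled in Section~\ref{sec:EO}. Norbury and Scott \cite{NS} studied the curve
\begin{equation}\label{eq:NScurve}
x=z+1/z,\qquad y=\ln z,
\end{equation}
and proved for $g=0,1$ that its invariants have the expansion
\begin{equation}\label{eq:NS}
\omega^g_n\sim\sum_{\bf b}\Big\langle\prod_{i=1}^n\tau_{b_i}(\omega)\Big\rangle^g\prod_{i=1}^n(b_i+1)!\,x_i^{-b_i-2}dx_i
\end{equation}
at $z_i=\infty$. The coefficients are the connected stationary Gromov-Witten invariants of $\bp^1$. One first removes $-\ln x\,dx$ from $\omega^0_1$ and $dx_1dx_2/(x_1-x_2)^2$ from $\omega^0_2$.

Dunin-Barkowski, Orantin, Shadrin and Spitz \cite{DOSS} proved \eqref{eq:NS} for all $g$. It has since been extended to the equivariant theory \cite{FLZ}, to non-stationary insertions \cite{BN}, and to lines with two orbifold points \cite{Ta,AHY}. In each of these results the spectral curve is rational.

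Stationary invariants are Hurwitz numbers with completed cycles \cite{OP}, and Norbury and Scott asked how general the link between the recursion and Hurwitz problems is. In this paper we extend \eqref{eq:NS} from the curve \eqref{eq:NScurve} to spectral curves of any genus. The starting point is that $x=w+q/w$ degenerates at $q=0$ to two copies of the $x$-line, with $dy=\pm dx/x$, meeting in a node. We show that every such node, on any spectral curve, contributes one copy of the stationary theory of $\bp^1$.

Let $(\bar C,x,\bar y,\bar B)$ be a spectral curve, not necessarily connected or compact, with invariants $\bar\omega^g_n$ and $\bar F^g$. A {\em node} is a pair of points $o_j^+,o_j^-$ at which $dx$ is finite and non-zero and $d\bar y$ has simple poles with residues $\kappa_j,-\kappa_j$. Given $m$ disjoint nodes, cut short slits at $o_j^+$ and $o_j^-$ and join them crosswise. Section~\ref{sec:smooth} constructs in this way a spectral curve $C$, the {\em smoothing} of $\bar C$. It depends on small non-zero parameters $q_1,\dots,q_m$, and the $j$th slit has length approximately $4|q_j|^{1/2}$. If $\bar C$ is compact and $\bar B$ is its Bergmann kernel, then $C$ is compact and carries the Bergmann kernel normalised on the $A$-cycles of $\bar C$ and the cycles around the slits.

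Take one copy of $\bp^1$ for each node, with point class $\omega_j$, and sum the disconnected invariants over all degrees:
\[
\langle\,\cdot\,\rangle^\bullet=\sum_{d_1,\dots,d_m\ge0}\ \prod_{j=1}^m\Big(\frac{\kappa_j^2q_j}{\hbar^2}\Big)^{d_j}\langle\,\cdot\,\rangle^\bullet_{d_1,\dots,d_m}.
\]
A 1-form $\theta$ which is holomorphic at the nodes defines a stationary insertion
\[
L\theta=\sum_{j=1}^m\sum_{b\ge0}\Big(\frac{\hbar}{\kappa_j}\Big)^{b+1}\tau_b(\omega_j)\Big[\partial_x^b\frac{\theta}{dx}\Big]_{o_j^-}^{o_j^+}.
\]
For a linear functional $\ell$ on 1-forms put $\bar Z(\ell)=\exp\sum_{g\ge0,n\ge1}\frac{\hbar^{2g-2+n}}{n!}\ell^{\otimes n}\bar\omega^g_n$. In $L\bar\omega^0_1$ and $L^{\otimes2}\bar\omega^0_2$ the singular parts are removed, as specified in Section~\ref{sec:smooth}. For $n\geq 0$ define generating functions $\Omega^g_n$ by
\begin{equation}\label{eq:Omega}
\sum_g\hbar^{2g-2+n}\Omega^g_n(p_1,\dots,p_n)=[t_1\cdots t_n]\ \ln\Big\langle\bar Z\Big(L+\sum_{i=1}^nt_i\,\mathrm{ev}_{p_i}\Big)\Big\rangle^\bullet,
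\end{equation}
where $t_i^2=0$ and $\mathrm{ev}_p$ is evaluation at a point $p\in\bar C$.

\begin{theorem}\label{th:main}
The Eynard-Orantin invariants of the smoothing $C$ of any spectral curve $\bar C$ at any finite set of disjoint nodes are
\[
\omega^g_n=\Omega^g_n\quad(g\ge0,\ n\ge1),\qquad F^g=\bar F^g+\Omega^g_0\quad(g\ge2).
\]
Here the $p_i$ lie outside fixed small discs around the nodes and the zeros of $dx$. The $\Omega^g_n$ in these equalities are power series in the $q_j$, and they converge on a polydisc independent of $g$ and $n$.
\end{theorem}

Suppose that $\bar C$ is two copies of the $x$-line with $\bar y=\pm\ln x$ and one node at $x=0$. Then $\bar Z(L)=1$, and on the first copy $L\bar B(x,\cdot)=\sum_b\hbar^{b+1}\tau_b(\omega)(b+1)!\,x^{-b-2}dx$. So this case of Theorem~\ref{th:main} is \eqref{eq:NS}, including its two exceptional terms.

Whenever $dx$ has no zeros on $\bar C$, no recursion remains on the right hand side of \eqref{eq:Omega}, and Theorem~\ref{th:main} gives closed formulae. For partitions $\lambda,\mu$ with transposes $\lambda',\mu'$, let $\cN(\lambda,\mu)$ be the multiset of integers
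\[
\{\lambda_i-k+\mu'_k-i+1:(i,k)\in\lambda\}\ \sqcup\ \{-(\mu_i-k+\lambda'_k-i+1):(i,k)\in\mu\}.
\]
Write $\pp_k(\lambda)$ for the shifted power sums of Section~\ref{sec:GW}, and $\mathrm B_{2g}$ for the Bernoulli numbers.

\begin{theorem}\label{th:part}
Let $\bar C$ be a union of spheres with coordinate $x$ and with their Bergmann kernels. On each sphere let $d\bar y=\sum_o\sigma_o\,dx/(x-x(o))$, summed over the points $o=o_j^\pm$ on that sphere, where $\sigma_o=\pm1$. Give an $m$-tuple of partitions $\lambda^1,\dots,\lambda^m$ the weight
\[
W(\lambda)=\prod_{j=1}^m\Big(\frac{q_j}{\hbar^2}\Big)^{|\lambda^j|}\Big(\frac{\dim\lambda^j}{|\lambda^j|!}\Big)^2\prod_{\{o,o'\}}\ \prod_{l\in\cN(\lambda^o,\lambda^{o'})}\Big(1+\frac{\hbar\, l}{x(o)-x(o')}\Big)^{-\sigma_o\sigma_{o'}}.
\]
Here $\lambda^o=\lambda^j$ for $o=o_j^\pm$, and $\{o,o'\}$ runs over pairs of distinct points on a common sphere. Then $\sum_g\hbar^{2g-2+n}(\omega^g_n-\bar\omega^g_n)$ is the joint cumulant, for these weights, of $T(p_1),\dots,T(p_n)$, where on each sphere
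\[
T=\sum_o\sigma_o\sum_{k\ge1}\hbar^k\pp_k(\lambda^o)\,(x-x(o))^{-k-1}dx.
\]
For $g\ge2$,
\[
F^g=[\hbar^{2g-2}]\ln\sum_\lambda W(\lambda)-\frac{\mathrm B_{2g}}{2g(2g-2)}\sum_{\{o,o'\}}\frac{\sigma_o\sigma_{o'}}{(x(o)-x(o'))^{2g-2}}.
\]
\end{theorem}

Suppose the nodes connect $N$ spheres and lie over distinct values $x(o_j^+)=x(o_j^-)$. Then $x:C\to\bp^1$ has degree $N$ and $C$ has genus $m-N+1$. The $2m$ critical values move freely with the $x(o_j^\pm)$ and $q_j$. So Theorem~\ref{th:part} applies on a non-empty open subset of the Hurwitz space of simple covers of any genus and any degree $N\geq2$.

The case $N=2$ contains a higher rank version of \eqref{eq:NS}. Let $M(r,d)$ be the moduli space of framed torsion free sheaves on $\bp^2$ of rank $r$ with $c_2=d$, and let $\mathcal V$ be its tautological bundle of rank $d$. Work equivariantly, with weights $\hbar,-\hbar$ on $\bc^2$ and distinct weights $a_1,\dots,a_r$ on the framing. Put $\varsigma(t)=e^{t/2}-e^{-t/2}$ and define
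\[
\sum_{k\ge1}\pi_k\frac{t^k}{k!}=\varsigma(\hbar t)\sum_{i\geq 0}t^i\mathrm{ch}_i(\mathcal V)+\Big(\frac1{\varsigma(\hbar t)}-\frac1{\hbar t}\Big)\sum_{j=1}^re^{ta_j},
\qquad
\langle\,\cdot\,\rangle_r=\sum_{d\ge0}\big((-1)^rq\big)^d\int_{M(r,d)}(\,\cdot\,).
\]
For $r=1$ and $a_1=0$ this is the stationary theory of $\bp^1$, with $\pi_k=k!\,\hbar^k\tau_{k-1}(\omega)$ \cite{LMN}.

\begin{theorem}\label{th:rank}
For small $q\neq0$ consider the curve
\begin{equation}\label{eq:SW}
P(x)=w+q/w,\qquad y=\ln w.
\end{equation}
Let $A_j$ be a small fixed circle around $a_j$ on the sheet where $w\sim x^r$. Let $P$ be the monic polynomial near $\prod(x-a_j)$ with $\oint_{A_j}x\,dy=2\pi i\,a_j$, and normalise the Bergmann kernel on the $A_j$. Then for all $n\geq 1$, at $w_i=\infty$,
\[
\sum_g\hbar^{2g-2+n}\omega^g_n\sim\sum_{\bf k}\langle\pi_{k_1}\cdots\pi_{k_n}\rangle_r^{\rm conn}\prod_{i=1}^nx_i^{-k_i-1}dx_i.
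\]
Here {\rm conn} denotes the joint cumulant, and one first removes $-\ln\prod(x-a_j)\,dx$ from $\omega^0_1$ and $dx_1dx_2/(x_1-x_2)^2$ from $\omega^0_2$. For $g\ge2$,
\[
F^g=[\hbar^{2g-2}]\ln\langle1\rangle_r-\frac{\mathrm B_{2g}}{2g(2g-2)}\sum_{i\ne j}(a_i-a_j)^{2-2g}.
\]
\end{theorem}

The series $\langle1\rangle_r$ is Nekrasov's partition function \cite{Ne}, and \eqref{eq:SW} is the Seiberg-Witten curve. Their relation in genus zero was proved in \cite{NO,NY}. The relation in all genera was predicted by Klemm and Su\l kowski \cite{KS}, from a formal matrix integral extending that of Eynard \cite{Ey1}. The closest rigorous result that we know is the remodeling theorem \cite{EO2,FLZ2}. It concerns mirror curves of toric Calabi-Yau 3-folds, among which are the $K$-theoretic analogues of \eqref{eq:SW}. We do not treat weights on $\bc^2$ with non-zero sum.

The invariants of any spectral curve can also be written with one copy of the Gromov-Witten theory of a point for each zero of $dx$ \cite{Ey2,DOSS}. That formula needs $y$ and $B$ on $C$ itself, whereas \eqref{eq:Omega} needs only $\bar C$. Our proof takes \eqref{eq:NS} for all $g$ as input. The idea of coupling solutions of the loop equations by a sum over graphs comes from \cite{KO,BS,ABDKS2}, and sewing formulae for the Bergmann kernel go back to Yamada \cite{Ya}.

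Section~\ref{sec:EO} recalls the recursion and constructs the smoothing. Section~\ref{sec:GW} puts \eqref{eq:NS} in the form that we need. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:part} deduces Theorems~\ref{th:part} and~\ref{th:rank} and extends the latter to arbitrary quivers. Section~\ref{sec:formulae} lists examples.

\section{Eynard-Orantin invariants}\label{sec:EO}

Our spectral curves have finitely many components. The differentials $dx$ and $dy$ are meromorphic, and $x,y$ may be multivalued. The zeros of $dx$, called {\em branch points}, are simple and finite in number, and $dy$ is finite and non-zero there. The bidifferential $B$ is symmetric, and its only singularity is a double pole $dz\,dz'/(z-z')^2$ on the diagonal. Near a branch point $\alpha$, let $p\mapsto\hat p$ be the involution preserving $x$.

Put $\omega^0_1=-y\,dx$ and $\omega^0_2=B$. For $S=\{1,\dots,n\}$ write
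\[
Q^g_{n+1}(p,p_S)=\omega^{g-1}_{n+2}(p,\hat p,p_S)+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=S}}\omega^{g_1}_{|I|+1}(p,p_I)\,\omega^{g_2}_{|J|+1}(\hat p,p_J),
\]
and let $\widetilde Q^g_{n+1}$ be the same expression without the terms containing $\omega^0_1$. The remaining invariants, called {\em stable}, are defined by
\begin{equation}\label{eq:rec}
\omega^g_{n+1}(p_0,p_S)=\sum_\alpha\Res_{p=\alpha}\frac{-\int_{\hat p}^pB(p_0,\cdot)}{2(y(p)-y(\hat p))\,dx(p)}\,\widetilde Q^g_{n+1}(p,p_S).
\end{equation}
For 1-forms without residues at the branch points, define the antisymmetric pairing $(\theta,\theta')=-\sum_\alpha\Res_\alpha(\int\theta)\,\theta'$. We use three standard facts \cite{EO,BEO,BS}, none of which needs compactness.
\begin{itemize}
\item The stable invariants are symmetric. In each variable $p$ they are finite linear combinations of the Taylor coefficients of $B(p,\cdot)$ at the branch points.
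\item The {\em loop equations} hold for all $g,n\geq0$. They say that $\big(\omega^g_{n+1}(p,p_S)+\omega^g_{n+1}(\hat p,p_S)\big)/dx$ and $Q^g_{n+1}/dx^2$ are holomorphic functions of $x$ near each branch point.
\item For $n\geq1$ and $2g-2+n\ge0$ the {\em dilaton equation} holds:
\begin{equation}\label{eq:dil}
\big(\omega^0_1,\omega^g_{n+1}(\cdot,p_S)\big)=(2g-2+n)\,\omega^g_n(p_S).
\end{equation}
\end{itemize}
For $n=0$ and $g\ge2$, equation \eqref{eq:dil} is the definition of $F^g=\omega^g_0$. If $\theta,\theta'$ are stable invariants, viewed as forms in one variable, then the first fact and the symmetry of $B$ give
\begin{equation}\label{eq:pair}
(\theta,B(\cdot,p))=\theta(p),\qquad(\theta,\theta')=0.
\end{equation}

\subsection{Smoothing the nodes}\label{sec:smooth}

Choose small disjoint discs $|\xi|\le\rho$ around the points $o_j^\pm$ and the branch points $\alpha$ of $\bar C$. The coordinate is $\xi=x-x(o_j^\pm)$ in the first case and $\xi=\sqrt{x-x(\alpha)}$ in the second. Let $D$ be the union of the discs, and discard any component of $\bar C$ which misses $D$. Near $o_j^\pm$ fix the branch
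\[
\bar y=\pm\kappa_j\ln\xi+\check y,\qquad\check y\text{ holomorphic},\quad\check y(0)=0.
\]
Let $\check B$ be $\bar B$ on $D\times D$, with $d\xi\,d\xi'/(\xi-\xi')^2$ subtracted when both points lie in the same disc. The {\em regularised} forms used in \eqref{eq:Omega} are $-\check y\,dx$ and $\check B$.

Let $H$ be the space of square integrable 1-forms on $\partial D$ with zero period on every circle. It splits as $H^+\oplus H^-$, spanned by the $d(\xi^k)$ and the $\xi^{-k-1}d\xi$ respectively, for $k\ge1$. For $\theta\in H$ and $p\notin D$ put
\[
\Pi\theta(p)=\frac1{2\pi i}\oint_{p'\in\partial D}\Big(\int^{p'}\bar B(p,\cdot)\Big)\theta(p').
\]
This depends only on $\theta^-$. Its boundary value is $\theta^-+M\theta^-$, where $M:H^-\to H^+$ is an integral operator whose kernel is a primitive of $\check B$. Call a holomorphic 1-form $\theta$ on the closure of $\bar C\setminus D$ {\em normalised} if its boundary value lies in $H$ and $\theta=\Pi\theta$. The Taylor coefficients of $\bar B(p,\cdot)$ at the centres of the discs are normalised. Since $\check B$ is symmetric,
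\begin{equation}\label{eq:iso}
\oint_{\partial D}\Big(\int\theta\Big)\theta'=0\quad\text{for normalised }\theta,\theta'.
\end{equation}
If $\bar C$ is compact and $\bar B$ is its Bergmann kernel, then $\theta$ is normalised exactly when its periods vanish on the circles and on the $A$-cycles. Indeed $\theta-\Pi\theta$ extends holomorphically over $D$.

Now replace the two discs at the $j$th node by the annulus
\[
\xi=u_j+\gamma_j(z+1/z),\qquad|\xi|\le\rho,
\]
attaching its end $|z|^{\pm1}>1$ to the circle around $o_j^\pm$. Replace the disc at $\alpha$ by the disc with coordinate $s=\sqrt{\xi^2-\delta_\alpha}$. Call the union of the new pieces $D'$ and the resulting surface $C$. The differential $dx$ extends to $C$, with zeros at $z=\pm1$ and $s=0$.

\begin{lemma}\label{lem:linear}
Let $u,\gamma,\delta$ be small and let $\beta\in H$ be holomorphic near $\partial D$. There is a unique pair consisting of a normalised form $\theta$ and an exact holomorphic form $df$ on $D'$ such that $\theta=df+\beta$ on $\partial D$. The boundary values of this pair are holomorphic in $(u,\gamma,\delta)$ near $0$.
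\end{lemma}

\begin{proof}
Each piece of $D'$ lies in the $z$-sphere or the $s$-sphere, and its complement there consists of discs with coordinate $1/\xi$. Given $v\in H^+$, the Cauchy integral on these spheres produces an exact holomorphic form on $D'$ with boundary value $v+Gv$, where $Gv\in H^-$. This form is unique, because a sphere has no holomorphic 1-forms.

Up to sign, the kernel of $G$ is a primitive of $dz\,dz'/(z-z')^2$ or $ds\,ds'/(s-s')^2$, with $d\xi\,d\xi'/(\xi-\xi')^2$ subtracted when both points are on the same circle. It is holomorphic near the circles and in the parameters. It vanishes on an annulus when $\gamma_j=0$ and on a disc when $\delta_\alpha=0$.

With $v=(df)^+$, the equation $\theta=df+\beta$ reads $\theta^-=Gv+\beta^-$ and $M\theta^-=v+\beta^+$. Eliminating $v$ gives
\begin{equation}\label{eq:linear}
(1-GM)\theta^-=\beta^--G\beta^+,
\end{equation}
and $1-GM$ is invertible since $G$ is small. The solution is holomorphic near $\partial D$ because $\beta$ and both kernels are.
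\end{proof}

On an annulus, if $v=df_\pm$ on the two circles, then up to a constant
\begin{equation}\label{eq:neck}
f=[f_+(\xi(z))]_{>0}+[f_-(\xi(z))]_{<0},
\end{equation}
where the subscripts select the positive and negative powers of $z$.

Lemma~\ref{lem:linear} defines $B$ on $C$. For $p'$ outside $D'$, require $B(\cdot,p')-\bar B(\cdot,p')$ to be normalised and $B(\cdot,p')$ to be holomorphic on $D'$. This is the case $\beta=-\bar B(\cdot,p')$. For $p'$ inside $D'$, require $B(\cdot,p')$ to be normalised and to have the standard double pole at $p'$. Here $\beta$ is the Bergmann kernel of the sphere containing $p'$. By uniqueness the result is unchanged when $\rho$ varies slightly, so $B$ is defined on all of $C\times C$.

Apply \eqref{eq:iso} to $B(\cdot,p)$ and $B(\cdot,p')$ for $p,p'\in D'$, and evaluate the integral by residues in $D'$. This gives $B(p,p')=B(p',p)$, which then holds everywhere by analytic continuation. In the compact case $B$ is the Bergmann kernel described in the introduction.

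It remains to choose $y$ and the parameters. Write $q_j=\eps_j^2$. We call $(C,x,y,B)$ a {\em smoothing} if the following hold.
\begin{itemize}
\item Outside $D'$ we have $y=\bar y+\eta$, where $\eta\,dx$ is normalised.
\item The function $y$ extends holomorphically over the new discs.
\item On the $j$th annulus $dy$ has a primitive $y$ for which $y-\kappa_j\ln z$ is holomorphic, with boundary values
\begin{equation}\label{eq:match}
y-\kappa_j\ln z=\pm\kappa_j\ln\frac{\xi}{\eps_jz^{\pm1}}+\check y+\eta.
\end{equation}
\end{itemize}
The logarithm on the right is the principal one. Changing the sign of $\eps_j$ only changes the sign of $z$.

\begin{proposition}\label{prop:smooth}
For small non-zero $\eps_j$ there is a unique family of smoothings for which $u_j/\eps_j$, $\gamma_j/\eps_j$, $\delta_\alpha$ are holomorphic in $(\eps_1,\dots,\eps_m)$ with values $0,1,0$ at the origin. Outside $D'$, and in the coordinates $s$ and $z\in\bc^*$, both $B$ and $y$ are holomorphic in the $\eps_j$ at the origin. There $y=\kappa_j\ln z$ on the $j$th annulus and $y=\bar y$ elsewhere.
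\end{proposition}

\begin{proof}
Put $u_j=\eps_jU_j$ and $\gamma_j=\eps_jV_j$, and drop the index $j$. We look for $\omega^0_1$ in the form $\bar\omega^0_1+\theta$ outside $D'$, $df$ on the new discs, and $-\kappa(\ln z\,dx+u\,dz/z)+df$ on the annuli. The boundary conditions become $\theta=df+\beta$. Here $\beta=-\bar\omega^0_1$ around the branch points, and around $o^\pm$
\[
\beta=\big(\pm\kappa\ln(V+Uz^{\mp1}+Vz^{\mp2})+\check y\big)dx-\kappa u\,dz/z.
\]
The last term is exactly what makes the periods of $\beta$ vanish. Lemma~\ref{lem:linear} therefore determines $\omega^0_1$. We obtain a smoothing precisely when $\omega^0_1$ vanishes at the zeros of $dx$, and we solve these equations for $U,V,\delta$.

By \eqref{eq:neck}, $f/\eps$ is holomorphic in the parameters on compact subsets of $z\in\bc^*$. At $\eps=0$ it equals $V(f_+'(0)z+f_-'(0)/z)$. Now set all $\eps_j=0$. On the circles at the nodes $G=0$ and $\beta^-=0$, so \eqref{eq:linear} does not involve $U$ or $V$. If also $\delta=0$, then $\theta=0$ and $f_\pm'(0)=\mp\kappa\ln V$. Hence
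\[
\frac{\omega^0_1}{\eps\,dz}\Big|_{z=\pm1}=\mp\kappa U-2\kappa V\ln V.
\]
For small $\delta$, on the circle around $\alpha$,
\[
-\bar y(\xi)\,dx=-\bar y(s)\,dx-\delta_\alpha\,d\bar y(s)+O(\delta^2).
\]
The first two terms on the right are holomorphic on the new disc. So $\theta=O(\delta^2)$, and $\omega^0_1/ds$ equals $-\delta_\alpha\bar y'(0)+O(\delta^2)$ at $s=0$, independently of $U$ and $V$.

Thus $(U,V,\delta)=(0,1,0)$ solves the equations at the origin, and the Jacobian there is block triangular and invertible. The implicit function theorem gives the family and the stated values of $y$. By continuity $dy\ne0$ at the branch points.
\end{proof}

\section{Gromov-Witten invariants}\label{sec:GW}

The insertion $\tau_b(\omega)$ stands for $\psi^b\mathrm{ev}^*\omega$ at a marked point, integrated against the virtual class of the space of stable maps to $\bp^1$. For a partition $\lambda$ put $\chi_\lambda(t)=\sum_{(i,k)\in\lambda}e^{t(k-i)}$, and define $\pp_k(\lambda)$ by
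\begin{equation}\label{eq:E}
E_\lambda(t)=\frac1t+\sum_{k\ge1}\pp_k(\lambda)\frac{t^k}{k!}=\frac1{\varsigma(t)}+\varsigma(t)\chi_\lambda(t).
\end{equation}
Okounkov and Pandharipande \cite{OP} proved that
\begin{equation}\label{eq:OP}
\Big\langle\prod_i\tau_{b_i}(\omega)\Big\rangle_d^\bullet=\sum_{|\lambda|=d}\Big(\frac{\dim\lambda}{d!}\Big)^2\prod_i\frac{\pp_{b_i+1}(\lambda)}{(b_i+1)!}.
\end{equation}
We accordingly write $\pp_{j,k}=k!\,\tau_{k-1}(\omega_j)$. Let $d_{j,k}^\pm(\theta)$ be the coefficient of $d(\xi^k)$ in the expansion of $\theta$ at $o_j^\pm$. Then
\begin{equation}\label{eq:L}
L=\sum_{j,\,k\ge1,\,\pm}\pm(\hbar/\kappa_j)^k\,\pp_{j,k}\,d_{j,k}^\pm.
\end{equation}
Since $\check y(0)=0$, the series $\ln\bar Z(L)$ has only positive powers of $\hbar$, with polynomials in the $\pp_{j,k}$ as coefficients. So \eqref{eq:Omega} is well defined.

Let $C_j$ be the sphere with $\xi=\eps_jX$, $X=z+1/z$ and $y=\kappa_j\ln z$. Its invariants are $(\kappa_j\eps_j)^{2-2g-n}$ times those of \eqref{eq:NScurve}. Let $c_{j,k}^\pm(\theta)$ be the coefficient of $\xi^{-k-1}d\xi$ in the expansion of $\theta$ at $z^{\pm1}=\infty$. Regularise $y$ there by subtracting $\pm\kappa_j\ln X$. Regularise $B$ by subtracting $d\xi\,d\xi'/(\xi-\xi')^2$ when both points are at the same end. The regularised forms are holomorphic at both ends.

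\begin{lemma}\label{lem:cum}
On $C_j$, the number $c_{j,k_1}^{\sigma_1}\otimes\cdots\otimes c_{j,k_n}^{\sigma_n}(\omega^g_n)$ is the coefficient of $\hbar^{2g-2+n}$ in the joint cumulant, for $\langle\,\cdot\,\rangle^\bullet$, of the insertions $\sigma_i(\hbar/\kappa_j)^{k_i}\pp_{j,k_i}$. Moreover $F^g(C_j)=0$ for $g\ge2$.
\end{lemma}

\begin{proof}
Cumulants of disconnected invariants are connected invariants, and the dimension constraint is $\sum k_i=2g-2+n+2d$. When all $\sigma_i=+$, the first claim is therefore \eqref{eq:NS} for all $g$ \cite{DOSS}, rescaled. The stable invariants and the regularised forms change sign under $z\mapsto1/z$ in any one variable, which gives the other signs.

For the second claim we work on \eqref{eq:NScurve}, where $\int y\,dx=xy-z+1/z$. The sum of the residues of $(z-1/z)\omega^g_1$ at $\pm1$ is a multiple of $\langle\tau_0(\omega)\rangle^g$, which vanishes for $g\ge2$. By the loop equations, $2xy\,\omega^g_1$ has the same residues at $\pm1$ as $-x\widetilde Q^g_1/dx$. This last form is rational and has no other poles, so these residues sum to zero.
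\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

We give a list of conditions which has at most one solution in formal series. The invariants of $C$ satisfy them, and so does a sum over graphs which equals $\Omega^g_n$.

\subsection{Formal systems}

Put $\eps_j=e_j\eps$ with fixed $e_j\neq0$. Write $\oo^g_n$ and $\mathring y$ for the invariants and the function $y$ of the disjoint union $\bar C\sqcup C_1\sqcup\dots\sqcup C_m$. Let $\Sigma$ be this union with the open discs around the $o_j^\pm$ and the discs $|X|>3$ removed.

A {\em formal system} is a family $\omega^g_n$, for $g\ge0$ and $n\ge1$, of Laurent series in $\eps$ whose coefficients are multidifferentials on $\Sigma$ and which satisfy the following conditions. In (B)--(D) the first variable varies, and the others lie in the interior of $\Sigma$, outside $D$.
\begin{enumerate}
\item[(A)] The coefficients of $\omega^g_n-\oo^g_n$ are holomorphic away from the branch points, and $\omega^0_1=-y\,dx$ with $y=\mathring y+O(\eps)$.
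\item[(B)] The loop equations hold at each order in $\eps$.
\item[(C)] On $\bar C$ the coefficients of $\omega^g_n-\oo^g_n$ are normalised.
\item[(D)] For $k\in\bz$, the Laurent coefficient of $X^{k-1}dX$ on the boundary circle $|z|^{\pm1}>1$ in $C_j$ is $\eps_j^k$ times the Laurent coefficient of $\xi^{k-1}d\xi$ on the circle around $o_j^\pm$. For $\omega^0_1$ we first subtract $\pm\kappa_j\ln X$ and $\pm\kappa_j\ln\xi$ from $y$.
\end{enumerate}

\begin{lemma}\label{lem:unique}
There is at most one formal system.
\end{lemma}

\begin{proof}
Suppose two systems differ, and choose $(g,n)$ where they differ with $2g-2+n$ least. Let $\theta$ be the lowest non-zero coefficient of the difference, as a form in the first variable.

Subtract the loop equations of the two systems. Only the terms containing $\omega^0_1$ survive in $Q^g_n$. By (A), near a branch point, both $\theta(p)+\theta(\hat p)$ and $\mathring y(\hat p)\theta(p)+\mathring y(p)\theta(\hat p)$ are $dx$ times a holomorphic function. This includes the case $(g,n)=(0,1)$. Hence $(\mathring y(p)-\mathring y(\hat p))\theta(p)/dx$ is holomorphic. Both $\mathring y(p)-\mathring y(\hat p)$ and $dx$ have simple zeros, so $\theta$ is holomorphic at the branch points.

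Condition (D) shows that the Laurent coefficients of $\theta$ with $k>0$ vanish on $C_j$, and that those with $k<0$ vanish on $\bar C$. Those with $k=0$ vanish by (C) and (D). So $\theta$ extends to a holomorphic form on each sphere $C_j$, and is zero there. On $\bar C$ we have $\theta^-=0$, so $\theta=\Pi\theta=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:analytic}
The invariants of $C$, expanded in $\eps$ at fixed values of $\xi$ on $\bar C$ and of $X$ on $C_j$, are a formal system.
\end{lemma}

\begin{proof}
For small $\eps$, equating $\xi$ or $X$ identifies any compact subset of $\Sigma$ containing no branch point with a subset of $C$. The identification preserves $dx$ and is holomorphic in $\eps$.

In the coordinates $z$ and $s$ the branch points are fixed, and the kernel of \eqref{eq:rec} has at most a simple pole in $\eps_j$. By Proposition~\ref{prop:smooth} and induction, each $\omega^g_n$ becomes holomorphic on the polydisc of that proposition after multiplication by a power of $\eps_1\cdots\eps_m$. This gives the expansions and (A).

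The loop equations say that certain integrals over fixed circles around the branch points vanish, so they pass to the coefficients. This is (B). Condition (C) holds for $\omega^0_1$ and $\omega^0_2$ by construction. It holds for the stable invariants because they are combinations of Taylor coefficients of $B$ at points of $D'$. Finally the forms are holomorphic on each sheet of $3|\eps_j|\le|\xi|\le\rho$, and together with \eqref{eq:match} this gives (D).
\end{proof}

\subsection{A sum over graphs}

Consider connected graphs with $n$ numbered leaves, decorated as follows. Each vertex $v$ has a genus $g_v\geq 0$ and a valence $n_v$, counting leaves. It is either {\em outer}, lying on $\bar C$, or {\em inner}, lying on some $C_j$. Each edge joins an outer vertex to a vertex on some $C_j$, and carries a sign and an integer $k\ge1$. The genus $g$ of the graph is given by $2g-2+n=\sum_v(2g_v-2+n_v)$.

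To find the weight of a graph, place $\oo^{g_v}_{n_v}$ at each vertex, using the regularised form at an unstable vertex without leaves. Evaluate at $p_i$ along the $i$th leaf, and apply $c_{j,k}^\pm\otimes d_{j,k}^\pm$ along each edge. Let $\Gamma^g_n$ be the sum of the weights of the graphs of genus $g$, each divided by the order of its automorphism group. For $n=0$ we take $g\ge2$, and an isolated vertex has weight $F^g$ of its curve.

An inner vertex contributes $\eps$ to the power $2-2g_v-n_v+\sum k$, with the sum over its edges. So a graph has order
\begin{equation}\label{eq:order}
2-2g-n+\sum_{v\text{ outer}}\Big(2g_v-2+n_v+\sum_{\text{edges at }v}k\Big).
\end{equation}
An outer vertex of type $(0,1)$ with an edge has zero weight unless $k\ge2$, since $\check y(0)=0$. In a graph with edges and non-zero weight, each bracket in \eqref{eq:order} is therefore at least $\frac12\sum k$. Hence only finitely many graphs contribute at each order.

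\begin{lemma}\label{lem:graph}
The $\Gamma^g_n$ with $n\geq1$ are a formal system.
\end{lemma}

\begin{proof}
The graphs without edges give $\oo^g_n$. The others are holomorphic away from the branch points. By \eqref{eq:order} they have order at least two when $(g,n)=(0,1)$. This proves (A).

Consider a graph with edges whose first leaf is at an outer vertex. This vertex carries either a stable invariant or a form $d_{j,k}^\pm\bar B(p,\cdot)$. Both are normalised, which proves (C).

The linear loop equation holds for each graph, because it holds at the vertex carrying the first leaf. The expression $Q^g_{n+1}$ formed from the $\Gamma$'s is a sum over possibly disconnected graphs with two special leaves $p,\hat p$. These graphs become connected when the vertices carrying $p$ and $\hat p$ are merged. Merge those vertices, or raise the genus by one if they already coincide, and delete the two leaves. The result is a graph of genus $g$ with a distinguished vertex. The ways of undoing this operation are exactly the terms of $Q$ for the invariants $\oo$ at that vertex. Their sum satisfies the quadratic loop equation identically in the other variables, so it still does after the edge functionals are applied. This proves (B).

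For (D), fix $j$ and a sign, and let the first point $p$ lie near $o_j^\pm$. A weight extends holomorphically over the disc, except in two cases. One is the graph without edges of type $(0,1)$, whose logarithm is removed in (D). In the other, $p$ is at a vertex of type $(0,2)$ with an edge labelled $(j,\pm,k)$, and
\[
d_{j,k}^\pm\bar B(p,\cdot)=\xi^{-k-1}d\xi+d_{j,k}^\pm\check B(p,\cdot).
\]
Let $R$ be the sum over graphs with the regularised form used at the vertex of $p$ in these two cases. It is holomorphic on the disc. Define $R'$ in the same way for $p$ near $z^{\pm1}=\infty$ in $C_j$, where the term split off is $d(\xi^k)$. It is holomorphic at that end.

Deleting the vertex of type $(0,2)$ leaves an arbitrary graph whose first leaf is on the other side, with $c_{j,k}^\pm$ or $d_{j,k}^\pm$ applied to that leaf. So the two expansions compared in (D) are
\[
R+\sum_{k\geq1}c_{j,k}^\pm(R')\,\xi^{-k-1}d\xi\qquad\text{and}\qquad R'+\sum_{k\geq1}d_{j,k}^\pm(R)\,d(\xi^k).
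\]
Both equal $R+R'$.
\end{proof}

\begin{lemma}\label{lem:free}
For $g\ge2$ we have $(\Gamma^0_1,\Gamma^g_1)=(2g-2)\Gamma^g_0$.
\end{lemma}

\begin{proof}
In a graph of genus $g$ without leaves, call an edge a {\em stem} if cutting it separates off a tree of genus zero. Orient each stem away from that tree.

The left hand side is a sum over pairs consisting of a tree of genus zero and a graph of genus $g$, each with one leaf. The pairing acts on the two vertices which carry the leaves. It vanishes if both are stable, by \eqref{eq:pair}. It also vanishes if neither is stable, since there are then no poles. Three cases remain.
\begin{enumerate}
\item The tree is a single vertex of type $(0,1)$. By \eqref{eq:dil} we obtain a graph without leaves and with a chosen stable vertex $v$, multiplied by $2g_v-2+n_v$.
\item The leaf of the tree is at a vertex of type $(0,2)$, and the other leaf is at a stable vertex. By \eqref{eq:pair} we obtain a graph with a chosen stem ending at a stable vertex, multiplied by $-1$.
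\item The leaf of the tree is at a stable vertex, and the other leaf is at a vertex of type $(0,2)$. We obtain a graph with a chosen stem starting at a stable vertex, multiplied by $+1$.
\end{enumerate}
A vertex of type $(0,2)$ starts as many stems as it ends. A vertex of type $(0,1)$ starts one stem and ends none. So the last two cases together count each graph $-N_1$ times, where $N_1$ is its number of vertices of type $(0,1)$. Adding the first case, the total multiplicity is $\sum_v(2g_v-2+n_v)=2g-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lem:unique}, \ref{lem:analytic} and~\ref{lem:graph}, the Laurent expansion of $\omega^g_n$ is $\Gamma^g_n$ for $n\ge1$. The pairing that defines $F^g$ is an integral over fixed circles, so Lemma~\ref{lem:free} gives the same conclusion for $n=0$.

Now let all $p_i$ lie on $\bar C$. By \eqref{eq:L}, the exponent of $\bar Z(L+\sum t_i\,\mathrm{ev}_{p_i})$ is a sum of outer vertices, with $\pm(\hbar/\kappa_j)^k\pp_{j,k}$ inserted on each half-edge. Expand the exponential, and write each moment of the insertions as a sum over set partitions of products of cumulants. Cumulants involving two different copies of $\bp^1$ vanish. By Lemma~\ref{lem:cum} the others are the weights of inner vertices.

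We obtain a sum over possibly disconnected graphs, and the logarithm selects the connected ones. A connected graph carries $\hbar^{2g-2+n}$. Hence $\Gamma^g_n=\Omega^g_n$ for $n\ge1$. For $n=0$ the isolated vertices add $\bar F^g+\sum_jF^g(C_j)=\bar F^g$.

The expansions therefore agree along every line $\eps_j=e_j\eps$ with all $e_j\ne0$. A power of $\eps_1\cdots\eps_m$ times $\omega^g_n$ is holomorphic on the polydisc of Proposition~\ref{prop:smooth}. Comparing homogeneous parts of Taylor series shows that $\omega^g_n$ itself is holomorphic there, with the stated Taylor series. The same applies to $F^g$.
\end{proof}

\section{Sums over partitions}\label{sec:part}

We use the standard identity, see \cite[Theorem 2.11]{NY},
\begin{equation}\label{eq:ext}
\chi_\lambda(t)+\chi_\mu(-t)+\varsigma(t)^2\chi_\lambda(t)\chi_\mu(-t)=\sum_{l\in\cN(\lambda,\mu)}e^{lt}.
\end{equation}
Let $L_\lambda$ be the functional on power series with $L_\lambda(1)=0$ and $L_\lambda(\xi^k)=\hbar^k\pp_k(\lambda)$. For a power series $\phi$ put
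\[
\Lambda_{\lambda\mu}(\phi)=L_\lambda\otimes L_\mu\big(\phi(\xi-\xi')\big)-\frac1\hbar L_\lambda\Big(\int\phi(\xi)\,d\xi\Big)-\frac1\hbar L_\mu\Big(\int\phi(-\xi)\,d\xi\Big).
\]

\begin{lemma}\label{lem:Lambda}
$\displaystyle\Lambda_{\lambda\mu}(\phi)=-\sum_{l\in\cN(\lambda,\mu)}\phi(\hbar l)+\sum_{g\ge1}\frac{(2g-1)\mathrm B_{2g}}{(2g)!}\,\hbar^{2g-2}\phi^{(2g-2)}(0).$
\end{lemma}

\begin{proof}
By linearity it suffices to take $\phi=e^{t\xi}$. Since $L_\lambda(e^{t\xi})=E_\lambda(\hbar t)-1/(\hbar t)$, the left hand side is $E_\lambda(\hbar t)E_\mu(-\hbar t)+(\hbar t)^{-2}$. Now apply \eqref{eq:E}, \eqref{eq:ext} and the expansion $t^{-2}-\varsigma(t)^{-2}=\sum_{g\geq1}(2g-1)\mathrm B_{2g}t^{2g-2}/(2g)!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:part}]
Here $\kappa_j=1$, and the stable invariants of $\bar C$ vanish. By \eqref{eq:OP}, the bracket $\langle\,\cdot\,\rangle^\bullet$ is a sum over $m$-tuples of partitions, weighted by the first product in $W(\lambda)$.

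On each sphere $\bar B=d_xd_{x'}\ln(x-x')$. At a point $o$ we have $\check y=\sum_{o'\ne o}\sigma_{o'}\phi_{oo'}(\xi)$, where $\phi_{oo'}(\xi)=\ln\big(1+\xi/(x(o)-x(o'))\big)$. Therefore
\[
\ln\bar Z(L)=\sum_{\{o,o'\}}\sigma_o\sigma_{o'}\Lambda_{\lambda^o\lambda^{o'}}(\phi_{oo'}).
\]
The first sum in Lemma~\ref{lem:Lambda} gives the second product in $W(\lambda)$. The second sum is independent of the partitions, and gives the Bernoulli term of $F^g$. Finally $L\bar B(p,\cdot)=T(p)$, and the terms of the exponent without $L$ give $\bar\omega^0_1$ and $\bar\omega^0_2$. The result follows from Theorem~\ref{th:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rank}]
Apply Theorem~\ref{th:part} to two spheres, with $o_j^\pm$ the point $x=a_j$ on the first and second sphere respectively. Put $P_0=\prod(x-a_j)$ and $\eps_j=\sqrt q/P_0'(a_j)$.

We first identify the smoothing. Define $w$ to be $P_0e^\eta$ on the first sphere, $qe^\eta/P_0$ on the second, and $\sqrt q\,e^y$ on the annuli. These definitions agree on the circles by \eqref{eq:match}. Since $\eta\,dx$ is holomorphic at infinity, $\eta=O(x^{-2})$ there. So $w$ is meromorphic on $C$, with a pole of order $r$ at one point over $x=\infty$, a zero of order $r$ at the other, and no further zeros or poles.

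The product of the two values of $w$ over $x$ is then the constant $q$. Their sum is a monic polynomial $P$ of degree $r$, which tends to $P_0$ as $q\to0$. The vanishing of the periods of $\eta\,dx$ says that $\oint_{A_j}x\,dy=2\pi i\,a_j$. These conditions determine $P$ near $P_0$, because at $q=0$ the periods divided by $2\pi i$ are the roots of $P$. Thus $C$ is the curve \eqref{eq:SW}.

We now use localisation \cite{Ne,NY}. The fixed points of $M(r,d)$ are the $r$-tuples of partitions of total size $d$. At such a point $\mathcal V$ has character $\sum_je^{a_j}\chi_{\lambda^j}(\hbar)$. The tangent weights are $a_i-a_j+\hbar l$, for all $i,j$ and $l\in\cN(\lambda^i,\lambda^j)$. The multiset $\cN(\lambda,\lambda)$ consists of the hook lengths and their negatives, and $\cN(\mu,\lambda)=-\cN(\lambda,\mu)$. By the hook formula, the tangent Euler class is
\[
(-1)^{rd}\prod_j\hbar^{2|\lambda^j|}\Big(\frac{|\lambda^j|!}{\dim\lambda^j}\Big)^2\prod_{i<j}\ \prod_{l\in\cN(\lambda^i,\lambda^j)}(a_i-a_j+\hbar l)^2.
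\]
Hence the fixed point has weight $W(\lambda)$ in $\langle\,\cdot\,\rangle_r$, each pair $i<j$ occurring once on each sphere. By \eqref{eq:E}, the series $\sum_k\pi_kx^{-k-1}dx$ restricts to the expansion of $T$ at infinity on the first sphere. Theorem~\ref{th:part} now gives both statements.
\end{proof}

Theorem~\ref{th:main} does not require compactness, and this allows other weights.

\begin{proposition}\label{prop:quiver}
Let $\phi_{ij}(\xi)=\phi_{ji}(-\xi)$, for $1\le i,j\le m$, be holomorphic germs vanishing at $0$. In $W(\lambda)$ replace the product over pairs by
\[
\exp\Big(-\frac12\sum_{i,j}\sum_{l\in\cN(\lambda^i,\lambda^j)}\phi_{ij}(\hbar l)\Big).
\]
Then the joint cumulants of the $\hbar^k\pp_k(\lambda^j)$ are computed in all genera by the Eynard-Orantin invariants of the smoothing of the following curve. It consists of discs $\Delta_j^\pm$ centred at $o_j^\pm$, with $x=\xi$. We put $\bar y=\ln\xi+\sum_i\phi_{ji}(\xi)$ on $\Delta_j^+$ and $\bar y=-\ln\xi$ on $\Delta_j^-$. The form $\check B$ is $d_\xi d_{\xi'}\phi_{ij}(\xi-\xi')$ on $\Delta_i^+\times\Delta_j^+$, and zero elsewhere.

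Precisely, the cumulant of the $\hbar^{k_i}\pp_{k_i}(\lambda^{j_i})$ is the coefficient of $\prod\xi_i^{-k_i-1}d\xi_i$ in $(-1)^n\sum_g\hbar^{2g-2+n}(\omega^g_n-\bar\omega^g_n)$ on $\prod\Delta_{j_i}^-$.
\end{proposition}

\begin{proof}
Here $\ln\bar Z(L)=\frac12\sum_{i,j}\Lambda_{\lambda^i\lambda^j}(\phi_{ij})$. For $p\in\Delta_j^-$ we have $L\bar B(p,\cdot)=-\sum_k\hbar^k\pp_k(\lambda^j)\xi^{-k-1}d\xi$. Apply Lemma~\ref{lem:Lambda} and Theorem~\ref{th:main}.
\end{proof}

{\em Remark.} Consider a quiver gauge theory with unitary gauge groups and with bifundamental or adjoint matter. Its fixed point weights differ from the first product in $W(\lambda)$ by factors $\prod_{l\in\cN(\lambda^i,\lambda^j)}(A+\hbar l)^{\pm1}$, where $A\ne0$ for generic parameters. After rescaling the $q_j$ they have the form in Proposition~\ref{prop:quiver}. So the recursion holds for every quiver and all ranks. The genus zero geometry for finite and affine $ADE$ quivers was found by Nekrasov and Pestun \cite{NP}.

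\section{Formulae}\label{sec:formulae}

\begin{itemize}
\item {\em Rank two.} Take $a_1=-a_2=a$, $A=2a$ and $P=x^2-u$. Summing over the fixed points with $d\le2$ gives
\[
\ln\langle1\rangle_2=\frac{2q}{\hbar^2A^2}+\frac{(5A^2-2\hbar^2)\,q^2}{\hbar^2A^4(A^2-\hbar^2)^2}+O(q^3).
\]
Since $\pi_1=\hbar(d-\frac1{12})$, the case $(g,n)=(0,1)$ of Theorem~\ref{th:rank} gives
\[
u=a^2+\frac{q}{2a^2}+\frac{5q^2}{32a^6}+O(q^3).
\]
This agrees with the inversion of the period $a=\frac1{2\pi}\int_0^{2\pi}\sqrt{u+2\sqrt q\cos t}\,dt$. In genus two,
\[
F^2=\frac1{120A^2}+\frac{11q^2}{A^{10}}+O(q^3).
\]

\item {\em A torus.} Take one sphere with one node, and put $A=x(o^+)-x(o^-)$. Then $C$ is a torus on which $dy$ is holomorphic and $dx$ has one double pole. The hook length identity of \cite{NO} gives $\sum_\lambda W(\lambda)=\prod_{k\ge1}\big(1-(-q/A^2)^k\big)^{A^2/\hbar^2-1}$. Hence, independently of $q$,
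\[
F^g=\frac{\mathrm B_{2g}}{2g(2g-2)}A^{2-2g},\qquad g\ge2.
\]

\item {\em The nodal limit.} For any $\bar C$, the invariants of $C$ have a limit as all $q_j\to0$, although branch points collide. Only degree zero invariants survive. In the limit, for $g\geq1$, the form $\omega^g_1$ has principal part
\[
\pm\kappa_j^{1-2g}\,(1-2^{1-2g})\,\zeta(1-2g)\,\xi^{-2g}d\xi
\]
at $o_j^\pm$. These are the principal parts prescribed in logarithmic topological recursion \cite{ABDKS1}.
\end{itemize}

\end{document}
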